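\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Amenability for iterated monodromy groups]{Amenability for iterated monodromy groups of branched coverings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the iterated monodromy group of every post-critically finite rational map is amenable. Matte Bon, Nekrashevych and Zheng established this when the Julia set is not the whole sphere. We remove that restriction, and we also drop the assumption that the map is holomorphic.

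More precisely, given any Thurston map, we consider the least Dirichlet energy of a unit section of a tempered flat bundle over each of the surfaces produced by Thurston's pullback iteration. These energies form a bounded, non-decreasing sequence. We show that the sequence vanishes, by a variational argument if the surfaces have bounded geometry and by cutting along short curves if they degenerate. Amenability of the iterated monodromy group follows.
\end{abstract}

\maketitle

\section{Introduction}

Self-similar groups have long been a source of amenable groups that cannot be assembled from simpler ones. The basilica group, studied by Grigorchuk and \.Zuk \cite{GZ} and proved amenable by Bartholdi and Vir\'ag \cite{BV}, was the first amenable group known not to be built from groups of subexponential growth. It is the iterated monodromy group of $z^2-1$. Every post-critically finite rational map has such a group, which is contracting and has the Julia set as its limit space \cite{Nek}, and it is a well-known question whether all of these groups are amenable. Bartholdi, Kaimanovich and Nekrashevych \cite{BKN} settled the case of polynomials, and further self-similar groups were treated in \cite{AAV,JNS}. The strongest result is due to Matte Bon, Nekrashevych and Zheng \cite{MNZ}. They proved that a finitely generated contracting group is amenable if its limit space has Ahlfors-regular conformal dimension less than $2$. This covers every post-critically finite rational map whose Julia set is not the sphere. It cannot apply when the Julia set is the sphere, and as far as we know the question has remained open in that case.

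In this paper we answer the question in full. Our main theorem, Theorem~\ref{thm:main}, states that the iterated monodromy group of every post-critically finite branched covering of the sphere is amenable. The map need not be holomorphic or expanding, and it may have Thurston obstructions.

Our strategy has a parallel in the work of Brownlowe, Buss, Gon\c{c}alves, Hume, Sims and Whittaker \cite{BBGHSW}, which builds on that of Nekrashevych \cite{NekC}. They answer a question about a self-similar action by moving it to the covering dynamics dual to the action, and they work with groupoids over graphs so that neither recurrence nor connectedness is needed. Our setting follows the second idea, though we use none of their theorems. We express amenability as the vanishing of a conformally invariant energy on the sphere, where the dynamics can act on it. Our induction then cuts the sphere into several spheres, and the resulting system corresponds to a self-similar groupoid that need not be recurrent.

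The central argument is easiest to see for a rational map $f$. Among flat Hilbert bundles whose holonomy is weakly contained in the regular representation of the group, choose a unit section $\phi$ of least energy. Tensoring the values of $\phi$ over the fibres of $f^m$ gives another such section with the same energy, which is therefore also a minimiser. But a tensor product can be a critical point of the energy only if its factors vary in mutually orthogonal directions, and a plane has room for just two of these. For large $m$ this forces $\phi$ to be parallel, so the group is amenable. Comparing a self-similar group with itself in this way goes back to the entropy arguments of \cite{BV,Kai}. Equivariant maps into Hilbert spheres were used by Besson, Courtois and Gallot \cite{BCG}, and their energy on surfaces has been studied by Song \cite{Song}. The regularity argument we need is Morrey's \cite{Mor}, and our treatment of short curves follows Douady and Hubbard \cite{DH} and Pilgrim \cite{Pil1,Pil2}.

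A concrete map to which the theorem applies, and the criterion of \cite{MNZ} does not, is $z\mapsto 1+(e^{2\pi i/3}-1)/z^3$; see Example~\ref{ex}. The theorem also covers obstructed expanding Thurston maps, whose conformal dimension can exceed $2$ \cite{HP}. Unlike \cite{MNZ}, we obtain no information about the Liouville property for random walks.

Section~\ref{sec:background} collects background and introduces an extension of the iterated monodromy group that is suited to induction. In Section~\ref{sec:energy} we define the energy and study its minimisers. Section~\ref{sec:dynamics} describes how the map acts on sections, and contains the orthogonality estimate. Section~\ref{sec:small} deals with cutting along curves. The main theorem is proved in Section~\ref{sec:main}.

\section{Background}\label{sec:background}

\subsection{Branched coverings and iterated monodromy groups}

A \emph{marked system} $(S,P,f)$ consists of a finite disjoint union $S$ of oriented $2$-spheres, a map $f:S\to S$ that restricts on each sphere to an orientation-preserving branched covering onto a sphere, and a finite set $P$ that contains $f(P)$ and all critical values of $f$. We write $\Sigma=S\setminus P$. Then $f^{-n}(\Sigma)\subseteq\Sigma$, and paths in $\Sigma$ lift under $f^n$. If $S$ is connected and $f$ has degree at least $2$, we call the system a \emph{Thurston map}. A post-critically finite rational map of degree at least $2$, marked by its post-critical set, is an example.

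The \emph{iterated monodromy group} at a component $W$ of $\Sigma$ is the quotient of $\pi_1(W)$ by the subgroup of loops all of whose lifts under all iterates of $f$ are closed \cite[Chapter~5]{Nek}. These groups together form a self-similar groupoid acting on a finite graph, possibly with sources, whose vertices are the spheres and whose edges are the preimages of a set of base points. We will only use the description by loops.

Our induction requires slightly larger groups. For a group $\Lambda$ and an integer $q\ge1$, let $\Lambda(q)$ be the intersection of all subgroups of index at most $q$, and let $T_q(\Lambda)=[\Lambda(q),\Lambda(q)]$. A loop in a connected surface $W$ is \emph{$q$-trivial in $W$} if it represents an element of $T_q(\pi_1(W))$. This depends only on its free homotopy class.

\begin{lem}\label{lem:qtrivial}
Let $W$ and $W'$ be connected surfaces with finitely generated fundamental groups.
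\begin{enumerate}
\item The group $\pi_1(W)/T_q(\pi_1(W))$ is virtually abelian.
\item A continuous map $W'\to W$ takes $q$-trivial loops to $q$-trivial loops. If the image of $\pi_1(W')$ is cyclic, it takes them to null-homotopic loops.
\item Under a covering $W'\to W$ of degree at most $d$, every lift of a $qd$-trivial loop is closed and $q$-trivial.
\end{enumerate}
\end{lem}
\begin{proof}
A finitely generated group has finitely many subgroups of index at most $q$, which gives~(1). Any homomorphism $\Lambda'\to\Lambda$ maps $\Lambda'(q)$ into $\Lambda(q)$, which gives~(2). If $\Lambda'$ has index at most $d$ in $\Lambda$, then $\Lambda(qd)\subseteq\Lambda'(q)$, which gives~(3).
\end{proof}

\begin{dfn}
Let $(S,P,f)$ be a marked system. We write $N_q(f)$ for the collection of loops $\gamma$ in $\Sigma$ such that, for every $n\ge0$, every lift of $\gamma$ under $f^n$ is closed and is $q$-trivial in its component of $\Sigma$. For a component $W$, the loops of $N_q(f)$ in $W$ form a normal subgroup of $\pi_1(W)$. We denote the quotient by $G_q(f,W)$, or by $G_q(f)$ if $S$ is connected.
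\end{dfn}

The iterated monodromy group at $W$ is a quotient of $G_q(f,W)$. The next lemma reduces the study of these groups to the case of one sphere.

\begin{lem}\label{lem:return}
Let $(S,P,f)$ be a marked system with $r$ spheres, on each of which $f$ has degree at most $d$. Let $W$ be a component of $\Sigma$. Let $f_W$ be the first return map to the sphere containing $W$ if that sphere is periodic, and its identity map otherwise. Then $G_q(f,W)$ is a quotient of $G_{qd^r}(f_W)$.
\end{lem}
\begin{proof}
Take $\gamma\in N_{qd^r}(f_W)$, and let $\gamma'$ be a lift of $\gamma$ under $f^n$. Let $j\ge0$ be least such that $f^j$ maps the sphere containing $\gamma'$ onto the sphere containing $W$. Then $j\le\min\{n,r\}$, and $f^j\circ\gamma'$ is either $\gamma$ or a lift of $\gamma$ under an iterate of $f_W$. So it is closed and $qd^r$-trivial. By Lemma~\ref{lem:qtrivial}, $\gamma'$ is closed and $q$-trivial. Hence $\gamma\in N_q(f)$.
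\end{proof}

Now let $(S,P,f)$ be a Thurston map of degree $d$, and put $\Gamma=\pi_1(\Sigma,t)$. Choose paths in $\Sigma$ from $t$ to its $d$ preimages. Recording the permutation of $f^{-1}(t)$ induced by a loop, together with its lifts closed up by these paths, gives the \emph{wreath recursion} $\Gamma\to\Gamma^d\rtimes\Sym_d$. A loop belongs to $N_q(f)$ if and only if it is $q$-trivial and all its lifts under $f$ are closed and belong to $N_q(f)$. So, for $G=G_q(f)$, the wreath recursion descends to a homomorphism
\begin{equation}\label{eq:psi}
\psi:G\to G^d\rtimes\Sym_d
\end{equation}
whose kernel embeds in $\Gamma/T_q(\Gamma)$. In particular, $\ker\psi$ is amenable.

\subsection{Tempered representations}\label{ss:tempered}

An orthogonal representation $\pi$ of a countable group $G$ on a real Hilbert space is \emph{tempered} if its complexification is weakly contained in the regular representation $\lambda$. Equivalently, $\|\pi(a)\|\le\|\lambda(a)\|$ for all $a\in\CC G$. We use the following standard facts; see \cite[Appendices F and G]{BHV}.
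\begin{enumerate}
\item[(T1)] Subrepresentations, direct sums and ultraproducts of tempered representations are tempered.
\item[(T2)] If $G$ acts on a set $Z$ with amenable stabilisers, then $\ell^2(Z)$ is tempered.
\item[(T3)] If a tempered representation has a nonzero invariant vector, then $G$ is amenable.
\item[(T4)] If $H$ is tempered and $\psi:G\to G^d\rtimes\Sym_d$ has amenable kernel, then the representation of $G$ on $H^{\otimes d}$ defined by $\psi$ is tempered.
\end{enumerate}
For (T4), note that $H^{\otimes d}$ is tempered for $G^d$, and hence for the finite extension $G^d\rtimes\Sym_d$. The regular representation of the latter pulls back to a multiple of $\ell^2(G/\ker\psi)$, and (T2) applies.

\subsection{The pullback sequence}\label{ss:pullback}

Let $(S,P,f)$ be a Thurston map of degree $d$ with $k=|P|\ge3$. Fix three points of $P$, and an orientation-preserving homeomorphism $h_0:S\to\RS$ sending them to $0,1,\infty$. By uniformisation there are homeomorphisms $h_n:S\to\RS$, normalised in the same way, such that each
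\[
f_n=h_n\circ f\circ h_{n+1}^{-1}
\]
is a rational map. Put $P_n=h_n(P)$, and write $\Sigma_n$ for $\Sigma$ with the complex structure induced by $h_n$. Each $\Sigma_n$ has a complete hyperbolic metric of area $2\pi(k-2)$.

A simple closed curve in $\Sigma$ is \emph{essential} if it is neither null-homotopic nor peripheral. We write $\ell_n(\gamma)$ for the length of the geodesic in $\Sigma_n$ homotopic to an essential curve $\gamma$. Pulling back by $f$ does not increase Teichm\"uller distance \cite{DH}, so the distances from $\Sigma_n$ to $\Sigma_{n+1}$ are bounded. Hence there exists $\kappa\ge1$ such that
\begin{equation}\label{eq:wolpert}
\kappa^{-1}\ell_n(\gamma)\le\ell_{n+1}(\gamma)\le\kappa\,\ell_n(\gamma)\quad\text{for all $n$ and $\gamma$.}
\end{equation}
We say that the sequence $(\Sigma_n)$ has \emph{bounded geometry} if the numbers $\ell_n(\gamma)$ are bounded away from $0$. In that case the spherical distances between distinct points of $P_n$ are bounded away from $0$, uniformly in $n$.

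We recall two facts of hyperbolic geometry \cite{DH,Hub}. First, there exists $\varepsilon_0>0$ such that, on any complete hyperbolic surface, the primitive closed geodesics of length less than $\varepsilon_0$ are simple and have pairwise disjoint collars, with modulus at least the reciprocal of the length. So $\Sigma_n$ has at most $k-3$ such geodesics. Second, if an annulus of modulus $M$ has essential core, then the corresponding geodesic has length at most $\pi/M$.

\section{The energy of a Thurston map}\label{sec:energy}

In this section we attach a number to each surface $\Sigma_n$. We show that these numbers are bounded, and that they are realised by sections satisfying uniform estimates.

\begin{ntn}\label{ntn}
Throughout this section and the next, $(S,P,f)$ is a Thurston map of degree $d$ with $k=|P|\ge3$, and $G=G_q(f)$ for some $q\ge1$. We write $Y\to\Sigma$ for the regular covering with deck group $G$, and $E_*=2\pi(k-2)$.
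\end{ntn}

A \emph{tempered bundle} is a flat bundle $V=Y\times_GH$ over $\Sigma$, where $H$ is a separable tempered representation of $G$. Its sections are the equivariant maps $Y\to H$. A \emph{unit section on $\Sigma_n$} is a section $\phi$ of a tempered bundle that has norm $1$ almost everywhere and is locally of class $W^{1,2}$ for the complex structure of $\Sigma_n$. In a holomorphic coordinate $x+iy$, put $|\nabla\phi|^2=\|\partial_x\phi\|^2+\|\partial_y\phi\|^2$. The measure $|\nabla\phi|^2\,dx\,dy$ does not depend on the coordinate, and we omit $dx\,dy$ from integrals.

\begin{dfn}
The \emph{energy} of a unit section $\phi$ on $\Sigma_n$ is $E_n(\phi)=\int_{\Sigma_n}|\nabla\phi|^2$. We write $e_n$ for the infimum of $E_n$ over all unit sections of all tempered bundles, and call $\phi$ a \emph{minimiser} if $E_n(\phi)=e_n$.
\end{dfn}

We begin with two upper bounds. The first uses the exponential weights of \cite{BCG}.

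\begin{lem}\label{lem:bound}
We have $e_n\le E_*$ for all $n$.
\end{lem}
\begin{proof}
Lift the hyperbolic metric of $\Sigma_n$ to $Y$, fix $o\in Y$, and put $\zeta(y)=(e^{-\dist(y,go)})_{g\in G}$. A ball of radius $R$ in $Y$ has area $O(e^R)$, so it contains $O(e^R)$ points of $Go$. Hence $\zeta$ is a locally Lipschitz equivariant map into $\ell^2(G)$. In the hyperbolic metric we have $|\nabla\zeta|\le\|\zeta\|$, so $\phi=\zeta/\|\zeta\|$ satisfies $|\nabla\phi|\le1$. Thus $E_n(\phi)$ is at most the area of $\Sigma_n$.
\end{proof}

\begin{lem}\label{lem:localise}
Let $\chi_0,\dots,\chi_r$ be locally Lipschitz functions on $\Sigma_n$ with $\sum_i\chi_i^2=1$. Suppose that for each $i\ge1$, the support of $\chi_i$ lies in a connected open set $W_i$ whose fundamental group has amenable image in $G$. Then every unit section $\phi$ on $\Sigma_n$ satisfies
\[
e_n\le\int\chi_0^2|\nabla\phi|^2+\sum_{i=0}^r\int|\nabla\chi_i|^2.
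\]
\end{lem}
\begin{proof}
Let $Z_i$ be the set of components of the preimage of $W_i$ in $Y$. By (T2), $\ell^2(Z_i)$ is tempered. For $y$ in this preimage, let $\xi_i(y)$ be the basis vector of the component containing $y$. Then $\chi_0\phi\oplus\chi_1\xi_1\oplus\dots\oplus\chi_r\xi_r$ is a unit section, and its energy is the right-hand side.
\end{proof}

We will take the $\chi_i$ to be sines and cosines of the following functions. An annulus of modulus $M$ carries a Lipschitz function $\theta$, equal to $0$ near one end and to $\pi/2$ near the other, with
\begin{equation}\label{eq:theta}
\int|\nabla\theta|^2\le 3/M.
\end{equation}

\begin{lem}\label{lem:exists}
For each $n$ there is a minimiser on $\Sigma_n$. In particular, if $e_n=0$ for some $n$, then $G$ is amenable.
\end{lem}
\begin{proof}
Choose unit sections $\phi_j:Y\to H_j$ with $E_n(\phi_j)\to e_n$. Let $H$ be the ultraproduct of the $H_j$ along a free ultrafilter $\omega$. For $\chi\in L^1(Y)$, taken with respect to hyperbolic area, the sequence $(\int\chi\phi_j)_j$ defines a vector $I(\chi)\in H$ of norm at most $\|\chi\|_1$. Hilbert spaces have the Radon--Nikodym property, so $I(\chi)=\int\chi\phi$ for a measurable map $\phi:Y\to H$ with $\|\phi\|\le1$. This map is equivariant because $I$ is. It takes values in a separable subrepresentation, which is tempered by (T1).

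Let $U\subseteq Y$ be a relatively compact coordinate square with Euclidean area $|U|$. Let $(\eta_i)$ be an orthonormal basis of Neumann eigenfunctions on $U$, with eigenvalues $\lambda_i\to\infty$. The coefficients $c_{ij}=\int_U\eta_i\phi_j$ satisfy
\[
\sum_i\|c_{ij}\|^2=|U|\quad\text{and}\quad\sum_i\lambda_i\|c_{ij}\|^2=\int_U|\nabla\phi_j|^2.
\]
The second sum is bounded in $j$, so the tails of the first are uniformly small. The coefficients of $\phi$ are the vectors $(c_{ij})_j\in H$. Hence $\int_U\|\phi\|^2=|U|$, which forces $\|\phi\|=1$ almost everywhere on $U$. Moreover, $\phi$ is of class $W^{1,2}$ on $U$, with $\int_U|\nabla\phi|^2\le\lim_\omega\int_U|\nabla\phi_j|^2$. Up to a null set, $\Sigma_n$ is a countable disjoint union of coordinate squares. Summing over them gives $E_n(\phi)\le e_n$.

If $e_n=0$, then $\phi$ is constant on $Y$. Its value is an invariant unit vector, and (T3) applies.
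\end{proof}

The next lemma says that a section of nearly minimal energy is nearly critical.

\begin{lem}\label{lem:variation}
Let $\Phi$ be a unit section on $\Sigma_n$ with $E_n(\Phi)\le e_n+\varepsilon$. Let $\Psi$ be a bounded, compactly supported $W^{1,2}$ section of the same bundle with $\langle\Phi,\Psi\rangle=0$ almost everywhere. Then
\[
\Big(\int\langle\nabla\Phi,\nabla\Psi\rangle\Big)^2\le\varepsilon\int|\nabla\Psi|^2.
\]
\end{lem}
\begin{proof}
For real $t$ we have $\|\Phi+t\Psi\|\ge1$. Radial projection onto the unit sphere is $1$-Lipschitz outside the open unit ball, so normalising $\Phi+t\Psi$ does not increase its Dirichlet integral. Hence
\[
0\le\varepsilon+2t\int\langle\nabla\Phi,\nabla\Psi\rangle+t^2\int|\nabla\Psi|^2
\]
for all $t$, and the result follows.
\end{proof}

We now prove the estimates on minimisers. The argument for~(2) is that of Morrey \cite{Mor}.

\begin{lem}\label{lem:regular}
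Let $\phi$ be a minimiser on $\Sigma_n$. Let $B(z_0,R)$ be a coordinate disc in $\Sigma_n$, over which we regard $\phi$ as a map into $H$.
\begin{enumerate}
\item If $a\in H$ and $u=\langle\phi,a\rangle$, then $\int\nabla u\cdot\nabla\chi=\int\chi u|\nabla\phi|^2$ for every bounded $W^{1,2}$ function $\chi$ with compact support in the disc.
\item There are constants $C,\alpha>0$, depending only on $k$, such that a representative of $\phi$ satisfies $\|\phi(z)-\phi(z')\|\le C(|z-z'|/R)^\alpha$ for $z,z'\in B(z_0,R/2)$.
\end{enumerate}
\end{lem}
\begin{proof}
For~(1), apply Lemma~\ref{lem:variation} with $\varepsilon=0$ and $\Psi=\chi(a-u\phi)$, and use that $\langle\phi,\nabla\phi\rangle=0$.

For~(2), fix $z$ in the disc, and let $D(r)$ be the energy of $\phi$ on $B(z,r)\subseteq B(z_0,R)$. For almost every $r$, the restriction of $\phi$ to $\partial B(z,r)$ is of class $W^{1,2}$, and
\[
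\tau(r):=\int_0^{2\pi}\|\partial_t\phi(z+re^{it})\|^2\,dt\le rD'(r).
\]
Suppose that $\tau(r)\le1/(8\pi)$. Then this restriction is a loop in the unit sphere of length at most $1/2$, so its harmonic extension $h$ to $B(z,r)$ satisfies $\|h\|\ge1/2$. Expanding in Fourier series gives $\int|\nabla h|^2\le\tau(r)$. Comparing $\phi$ with $h/\|h\|$, we obtain $D(r)\le4\tau(r)$. If instead $\tau(r)>1/(8\pi)$, then $D(r)\le E_*\le8\pi E_*\tau(r)$ by Lemma~\ref{lem:bound}.

In both cases $D(r)\le8\pi E_*\,rD'(r)$. Integrating gives $D(r)\le E_*(r/\rho)^{2\alpha}$ whenever $r\le\rho$ and $B(z,\rho)\subseteq B(z_0,R)$, where $\alpha=1/(16\pi E_*)$. Morrey's Dirichlet growth theorem \cite[Theorem~7.19]{GT} now bounds the H\"older seminorm of $\langle\phi,a\rangle$, uniformly over unit vectors $a$. Letting $a$ run through a countable dense set proves~(2).
\end{proof}

\section{Dynamics on flat bundles}\label{sec:dynamics}

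In this section we use $f$ to carry sections from $\Sigma_{n+1}$ to $\Sigma_n$. This operation preserves energy, and we estimate how far its output is from being a minimiser.

Given a flat Hilbert bundle $V$ over $\Sigma$ and a section $\phi$, define a flat bundle $f_\otimes V$ and a section $f_\otimes\phi$ by
\[
(f_\otimes V)_z=\bigotimes_{w\in f^{-1}(z)}V_w\quad\text{and}\quad(f_\otimes\phi)(z)=\bigotimes_{w\in f^{-1}(z)}\phi(w).
\]
The tensor products are indexed by the fibre, so no ordering is involved. Applying this construction $m$ times gives the same construction for $f^m$.

\begin{prp}\label{prp:monotone}
Resume Notation~\ref{ntn}. If $\phi$ is a unit section on $\Sigma_{n+m}$, then $\Phi=f^m_\otimes\phi$ is a unit section on $\Sigma_n$, and $E_n(\Phi)=E_{n+m}(\phi)$. In particular, $e_0\le e_1\le e_2\le\dots\le E_*$.
\end{prp}
\begin{proof}
It suffices to treat $m=1$. Let $\phi$ be a section of $V=Y\times_GH$. Parallel transport in $f_\otimes V$ around a loop is the tensor product of the parallel transports in $V$ along its lifts. So the holonomy of $f_\otimes V$ is the representation on $H^{\otimes d}$ defined by~\eqref{eq:psi}, which is tempered by (T4).

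Over a disc in $\Sigma_n$ we have $\Phi=\bigotimes_F\phi\circ F$, where $F$ runs over the inverse branches of $f$. These are conformal maps into $\Sigma_{n+1}$. Each $\phi\circ F$ has norm $1$ and is orthogonal to its derivatives, so
\begin{equation}\label{eq:additive}
|\nabla\Phi|^2=\sum_F|\nabla(\phi\circ F)|^2.
\end{equation}
By conformal invariance, $E_n(\Phi)$ is the energy of $\phi$ on $f^{-1}(\Sigma)\subseteq\Sigma_{n+1}$. This set has finite complement, so $E_n(\Phi)=E_{n+1}(\phi)$.
\end{proof}

It follows that $e_{n+m}-e_n\to0$ as $n\to\infty$. The following estimate turns this into approximate orthogonality of gradients.

\begin{prp}\label{prp:cross}
Resume Notation~\ref{ntn}, and let $\phi$ be a minimiser on $\Sigma_{n+m}$. Let $U$ be a coordinate disc in $\Sigma_n$, and let $F_1,F_2$ be distinct inverse branches of $f^m$ on $U$. For $i=1,2$, let $a_i$ be a parallel section of norm $1$ over $F_i(U)$, and put $u_i=\langle\phi,a_i\rangle\circ F_i$. Then every $\chi\in C_c^\infty(U)$ satisfies
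\[
\Big(\int\chi\,\nabla u_1\cdot\nabla u_2\Big)^2\le(e_{n+m}-e_n)\Big(\int|\nabla\chi|^2+13E_*\|\chi\|_\infty^2\Big).
\]
\end{prp}
\begin{proof}
Let $\Phi=f^m_\otimes\phi$, so that $E_n(\Phi)=e_{n+m}$. Trivialise the bundles over $U$, and write $\Phi=\phi_1\otimes\phi_2\otimes\Xi$, where $\phi_i=\phi\circ F_i$ and $\Xi$ is the product of the remaining factors. Put $b_i=a_i-u_i\phi_i$ and
\[
\Psi=\chi\,b_1\otimes b_2\otimes\Xi.
\]
We have $\langle b_i,\phi_i\rangle=0$, and so $\langle\Phi,\Psi\rangle=0$. Also $\|b_i\|\le1$ and $|\nabla b_i|\le2|\nabla\phi_i|$. Hence~\eqref{eq:additive} gives $|\nabla\Psi|\le|\nabla\chi|+5|\chi||\nabla\Phi|$, and therefore
\[
\int|\nabla\Psi|^2\le2\int|\nabla\chi|^2+50E_*\|\chi\|_\infty^2.
\]

Let $\partial$ denote $\partial_x$ or $\partial_y$, and expand $\langle\partial\Phi,\partial\Psi\rangle$ by the product rule. Every term containing a factor $\langle\phi_i,b_i\rangle$ vanishes, which leaves
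\[
\langle\partial\Phi,\partial\Psi\rangle=\chi\langle\partial\phi_1,b_1\rangle\langle\phi_2,\partial b_2\rangle+\chi\langle\phi_1,\partial b_1\rangle\langle\partial\phi_2,b_2\rangle.
\]
Since $\langle\partial\phi_i,b_i\rangle=\partial u_i=-\langle\phi_i,\partial b_i\rangle$, we obtain $\langle\nabla\Phi,\nabla\Psi\rangle=-2\chi\,\nabla u_1\cdot\nabla u_2$. Now apply Lemma~\ref{lem:variation} with $\varepsilon=e_{n+m}-e_n$.
\end{proof}

\section{The small spheres of an invariant multicurve}\label{sec:small}

In this section we show that a degenerating pullback sequence allows us to cut the sphere into spheres with fewer marked points. We then compare the groups before and after cutting.

A \emph{multicurve} is a nonempty finite set $\Cc$ of disjoint, pairwise non-isotopic essential curves in $\Sigma$. Its \emph{pieces} are the components of the complement of these curves in $\Sigma$. By a \emph{lift} of an essential curve $\gamma$ we mean here an essential component of $f^{-1}(\gamma)$, up to isotopy in $\Sigma$. We call $\Cc$ \emph{invariant} if the lifts of its curves are precisely its curves. The following lemma is a weak form of Pilgrim's theorem on canonical obstructions \cite{Pil1}, and its proof uses the estimates of \cite{DH}.

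\begin{lem}\label{lem:short}
Let $(S,P,f)$ be a Thurston map of degree $d$ with $k=|P|\ge3$, and suppose that $(\Sigma_n)$ does not have bounded geometry. Then for every $\varepsilon>0$ there exist $n$ and an invariant multicurve $\Cc$ such that $\ell_n(\gamma)<\varepsilon$ for all $\gamma\in\Cc$.
\end{lem}
\begin{proof}
Put $L=\pi(dk+1)\kappa$. We claim that the following hold for all $n$.
\begin{enumerate}
\item[(a)] Every lift $\gamma'$ of $\gamma$ satisfies $\ell_n(\gamma')\le L\ell_n(\gamma)$.
\item[(b)] If $L\ell_n(\gamma')<\varepsilon_0$, then $\gamma'$ is a lift of some $\gamma$ with $\ell_n(\gamma)\le L\ell_n(\gamma')$.
\end{enumerate}
Give $f^{-1}(\Sigma)\subseteq\Sigma_{n+1}$ its own hyperbolic metric. Then $f$ is a local isometry onto $\Sigma_n$, and the inclusion into $\Sigma_{n+1}$ does not increase lengths. So $\ell_{n+1}(\gamma')\le d\ell_n(\gamma)$ in~(a), and~\eqref{eq:wolpert} applies.

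For~(b), the collar of $\gamma'$ in $\Sigma_{n+1}$ has modulus at least $1/(\kappa\ell_n(\gamma'))$, and it contains at most $dk$ points of $f^{-1}(P)$. So it has a concentric subannulus in $f^{-1}(\Sigma)$ of modulus at least $\pi/(L\ell_n(\gamma'))$. The corresponding simple geodesic of $f^{-1}(\Sigma)$ is isotopic to $\gamma'$ in $\Sigma$, and has length at most $L\ell_n(\gamma')<\varepsilon_0$. It therefore covers a simple closed geodesic $\gamma$ of $\Sigma_n$ that is no longer. This proves the claim.

Now choose $n$ and $\gamma_0$ with $L^{2k}\ell_n(\gamma_0)<\min\{\varepsilon,\varepsilon_0\}$. By~(b) there are curves $\gamma_1,\dots,\gamma_{k-3}$, of length at most $L^{k-3}\ell_n(\gamma_0)$, such that each $\gamma_i$ is a lift of $\gamma_{i+1}$. At most $k-3$ isotopy classes have length less than $\varepsilon_0$, so two of $\gamma_0,\dots,\gamma_{k-3}$ coincide. We obtain a nonempty set $\Cc_0$ of these curves, each of which is a lift of a curve in $\Cc_0$.

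Let $\Cc_{i+1}$ be the set of lifts of curves in $\Cc_i$. Then $\Cc_0\subseteq\Cc_1\subseteq\cdots$. For $i\le k$, (a) shows that the curves of $\Cc_i$ have length less than $\min\{\varepsilon,\varepsilon_0\}$, so $\Cc_i$ is a multicurve with at most $k-3$ elements. Hence $\Cc_i=\Cc_{i+1}$ for some $i<k$, and we take $\Cc=\Cc_i$.
\end{proof}

The marked system in the next result is the one that appears in Pilgrim's decomposition of a Thurston map \cite{Pil2}.

\begin{prp}\label{prp:small}
Let $(S,P,f)$ be a Thurston map of degree $d$ with $k=|P|\ge3$, and let $\Cc$ be an invariant multicurve. There is a marked system $(\hat S,\hat P,\hat f)$, with fewer than $k$ marked points on each sphere, such that the components of $\hat S\setminus\hat P$ are the pieces of $\Cc$. For every $q$ and every piece $W$, the image of $\pi_1(W)$ in $G_q(f)$ is a quotient of $G_{qd}(\hat f,W)$.
\end{prp}
\begin{proof}
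Let $\hat S$ be the disjoint union of the end compactifications of the pieces, and let $\hat P$ be the set of ends. Each boundary curve of a piece cuts off at least two points of $P$, so each piece has fewer than $k$ ends.

Consider the preimage under $f$ of the curves of $\Cc$. Its essential components form one nonempty parallel family for each curve of $\Cc$. Remove from $\Sigma$ the closed annulus, or single curve, spanned by each family. This leaves one region isotopic to each piece $W$. Each inessential component bounds a closed disc containing at most one point of $P$. Remove these discs, and the remaining points of $f^{-1}(P)$, from the region isotopic to $W$. What is left is a component $W'$ of the preimage of some piece. Collapsing the discs gives an orientation-preserving homeomorphism $j_W$ of $W'$ onto the complement of a finite set in $W$, and $j_W$ is homotopic in $\Sigma$ to the inclusion of $W'$. Every component of the preimage of a piece, other than those of the form $W'$, lies in one of the removed annuli or discs. So its fundamental group has cyclic image in $\pi_1(\Sigma)$.

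Each $f\circ j_W^{-1}$ is a finite covering onto a piece, so it extends to a branched covering between end compactifications. The extension sends ends to ends, and its critical values are ends. These extensions define $\hat f$.

It remains to show that $N_{qd}(\hat f)\subseteq N_q(f)$. Take $\gamma\in N_{qd}(\hat f)$. By Lemma~\ref{lem:qtrivial}, $\gamma$ is $q$-trivial in $\Sigma$, and each lift $\gamma'$ of this loop under $f$ is closed and $q$-trivial in its component of the preimage. If this component has the form $W'$, then $\gamma'$ is homotopic in $\Sigma$ to $j_W\circ\gamma'$. This is a lift of $\gamma$ under $\hat f$, and so belongs to $N_{qd}(\hat f)$. Otherwise $\gamma'$ is null-homotopic in $\Sigma$ by Lemma~\ref{lem:qtrivial}(2). Induction on $n$ now shows that, for every $\gamma\in N_{qd}(\hat f)$, all lifts of $\gamma$ under $f^n$ are closed and $q$-trivial in $\Sigma$.
\end{proof}

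\section{Amenability via energy}\label{sec:main}

In this section we prove our main result by showing that $e_0=0$. The argument depends on whether the pullback sequence has bounded geometry.

\begin{thm}\label{thm:main}
Let $(S,P,f)$ be a marked system. Then $G_q(f,W)$ is amenable for every $q\ge1$ and every component $W$ of $S\setminus P$. In particular, the iterated monodromy group of every Thurston map, and hence of every post-critically finite rational map, is amenable.
\end{thm}

\subsection{The bounded case}

Throughout this subsection we resume Notation~\ref{ntn} and assume that $(\Sigma_n)$ has bounded geometry. We use $h_n$ to identify $\Sigma_n$ with $\RS\setminus P_n$. We first need a compactness statement for the maps $f_n$.

\begin{lem}\label{lem:compact}
Every sequence of triples of the form $(P_{n+1},P_n,f_n)$ has a subsequence converging to a triple $(Q,Q',g)$, where $Q$ and $Q'$ have $k$ points and $g$ is a rational map of degree $d$. The set $Q'$ contains $g(Q)$ and the critical values of $g$.
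\end{lem}
\begin{proof}
By bounded geometry we may assume that $P_{n_j+1}\to Q$ and $P_{n_j}\to Q'$, where $Q$ and $Q'$ have $k$ points. Choose diffeomorphisms $\alpha_j$ of $\RS$ that converge to the identity in $C^1$ and satisfy $\alpha_j(P_{n_j})=Q'$. The surface $\RS\setminus Q'$ has finitely many coverings of degree $d$ up to isomorphism. So, after passing to a subsequence, $\alpha_j\circ f_{n_j}=g_0\circ\beta_j$ for a fixed rational map $g_0$ and homeomorphisms $\beta_j$. The $\beta_j$ are quasiconformal with dilatations tending to $1$, and they map $0,1,\infty$ into the finite set $g_0^{-1}(Q')$. Hence a subsequence converges uniformly to a M\"obius map $\beta$, and $f_{n_j}\to g_0\circ\beta$ along it. The last statement passes to the limit.
\end{proof}

Let $\Kk$ be the compact closure of the set of triples $(P_{n+1},P_n,f_n)$. The next lemma says that long compositions of maps from $\Kk$ cannot be at most two-to-one on a set of positive area.

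\begin{lem}\label{lem:null}
Let $(Q_m,Q_{m+1},g_m)\in\Kk$ for $m\ge0$, and put $R_m=g_{m-1}\circ\dots\circ g_0$. Let $A\subseteq\RS$ be a Borel set such that, for every $m$, almost every point has at most two preimages in $A$ under $R_m$. Then $A$ has zero area.
\end{lem}
\begin{proof}
For $(Q,Q',g)\in\Kk$, let $\|g'(z)\|$ be the norm of the derivative with respect to the hyperbolic metrics of $\RS\setminus Q$ and $\RS\setminus Q'$. It is the ratio of the hyperbolic densities of $\RS\setminus g^{-1}(Q')$ and $\RS\setminus Q$ at $z$. The set $g^{-1}(Q')$ has $d(k-2)+2>k$ points, so it strictly contains $Q$. By the Schwarz lemma, the ratio takes values in $(1,\infty]$ for $z\notin Q$. It depends continuously on $z$ and on the triple. So for each $\delta>0$ it is bounded below by a constant greater than $1$, uniformly on $\Kk$, at points whose spherical distance from $Q$ is at least $\delta$.

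Let $\mu_m$ be hyperbolic area on $\RS\setminus Q_m$. Discard from $A$ the countable set $\bigcup_mR_m^{-1}(Q_m)$, and put $J_m(z)=\prod_{i<m}\|g_i'(R_i(z))\|^2\ge1$. By the change of variables formula, every Borel set $Z$ satisfies
\begin{equation}\label{eq:area}
\int_{A\cap R_m^{-1}(Z)}J_m\,d\mu_0\le2\mu_m(Z).
\end{equation}
Taking $Z=\RS$ shows that $J_m$ is bounded in $m$ at almost every point of $A$. By the first paragraph, $\dist(R_m(z),Q_m)\to0$ at every such point $z$. Now let $Z_{m,\delta}$ be the spherical $\delta$-neighbourhood of $Q_m$. Fatou's lemma and~\eqref{eq:area} give
\[
\mu_0(A)\le2\sup_m\mu_m(Z_{m,\delta}).
\]
The points of each $Q_m$ are uniformly separated. Comparison with a punctured disc of fixed radius therefore shows that the right-hand side tends to $0$ with $\delta$.
\end{proof}

\begin{prp}\label{prp:bounded}
Resume Notation~\ref{ntn}. If $(\Sigma_n)$ has bounded geometry, then $e_n=0$ for all $n$.
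\end{prp}
\begin{proof}
By Proposition~\ref{prp:monotone}, the $e_n$ increase to a finite limit $e$. Suppose that $e>0$. By Lemma~\ref{lem:compact} and a diagonal argument, there are $n_j\to\infty$ such that
\[
(P_{n_j-m},P_{n_j-m-1},f_{n_j-m-1})\to(Q_m,Q_{m+1},g_m)\in\Kk
\]
for every $m\ge0$. Define $R_m$ as in Lemma~\ref{lem:null}. It is the limit of the rational maps $R_{m,j}=h_{n_j-m}\circ f^m\circ h_{n_j}^{-1}$. Let $\phi_j$ be a minimiser on $\Sigma_{n_j}$. We will pass to further subsequences without changing notation.

We first show that the energy does not escape into the cusps. About each $p\in Q_0$ choose open round discs $D_p'\subset D_p$, with the $D_p$ disjoint, that bound an annulus of modulus at least $6k/e$. For large $j$, each $D_p$ contains exactly one point of $P_{n_j}$, and this point lies in $D_p'$. So $D_p\setminus P_{n_j}$ has cyclic fundamental group. Take $\theta_p$ as in~\eqref{eq:theta}, equal to $\pi/2$ on $D_p'$ and to $0$ outside $D_p$. Apply Lemma~\ref{lem:localise} to the functions $\chi_0=\cos(\sum_p\theta_p)$ and $\sin\theta_p$. For the compact set $Z=\RS\setminus\bigcup_pD_p'\subset\CC$ and large $j$, we obtain
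\[
\int_Z|\nabla\phi_j|^2\ge e_{n_j}-e/2\ge e/4.
\]

Next we extract a non-constant limit function. By Lemma~\ref{lem:regular}(2), there exists $r>0$ such that, for large $j$, the $\phi_j$ are equicontinuous and have oscillation at most $1$ on the discs of radius $r$ centred in $Z$. Cover $Z$ by finitely many of the concentric discs of radius $r/2$. After passing to a subsequence, we find $z_0\in Z$ and $c>0$ such that the energy of $\phi_j$ on $B(z_0,r/2)$ is at least $c$ for all $j$. On $B=B(z_0,r)$, put
\[
a_j=\phi_j(z_0)\quad\text{and}\quad v_j=\langle\phi_j,a_j\rangle.
\]
Then $1/2\le v_j\le1$, and we may assume that $v_j$ converges uniformly on $B$ to a function $v$.

Fix a non-negative $\chi\in C_c^\infty(B)$, and put $w=v_i-v_j$. Applying Lemma~\ref{lem:regular}(1) to $v_i$ and to $v_j$ with test function $\chi w$ gives
\[
\int\chi|\nabla w|^2\le2E_*\|\chi\|_\infty\|w\|_\infty+\|w\|_\infty\|\nabla\chi\|_2\|\nabla w\|_2.
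\]
Since $\|\nabla w\|_2\le2E_*^{1/2}$, it follows that $v_j\to v$ strongly in $W^{1,2}_{\mathrm{loc}}(B)$. If $\chi=1$ on $B(z_0,r/2)$, then Lemma~\ref{lem:regular}(1) also gives
\[
\int\nabla v\cdot\nabla\chi=\lim_j\int\chi v_j|\nabla\phi_j|^2\ge c/2.
\]
Hence $A=\{z\in B\mid\nabla v(z)\ne0\}$ has positive area.

Finally, we show that $A$ satisfies the hypothesis of Lemma~\ref{lem:null}. Fix $m$, and let $U$ be a disc whose closure misses $Q_m$. Suppose that $F$ and $F'$ are distinct inverse branches of $R_m$ that map the closure of $U$ into $B$. They are the limits, in $C^1$ on that closure, of distinct inverse branches $F_j$ and $F_j'$ of $R_{m,j}$. Apply Proposition~\ref{prp:cross}, using the parallel section determined by $a_j$ over both images. Since $e_{n_j}-e_{n_j-m}\to0$, we get
\[
\int\chi\,\nabla(v_j\circ F_j)\cdot\nabla(v_j\circ F_j')\to0\quad\text{for all }\chi\in C_c^\infty(U).
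\]
By conformal invariance, $\nabla((v_j-v)\circ F_j)\to0$ in $L^2(U)$. Approximating $v$ by smooth functions shows that $\nabla(v\circ F_j)\to\nabla(v\circ F)$ in $L^2(U)$. The same holds for $F'$. Therefore
\[
\nabla(v\circ F)\cdot\nabla(v\circ F')=0\quad\text{almost everywhere on }U.
\]
Three pairwise orthogonal vectors in the plane cannot all be nonzero. Letting $U$ run through a countable base, we deduce that almost every point has at most two preimages in $A$ under $R_m$. So Lemma~\ref{lem:null} shows that $A$ has zero area, a contradiction.
\end{proof}

\subsection{The degenerating case}

When the pullback sequence degenerates, we bound the energy by using the long collars around the short curves.

\begin{prp}\label{prp:degenerate}
Resume Notation~\ref{ntn}, and suppose that $(\Sigma_n)$ does not have bounded geometry. Suppose that the conclusion of Theorem~\ref{thm:main} holds for all marked systems with fewer than $k$ marked points on each sphere. Then $e_0=0$.
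\end{prp}
\begin{proof}
Fix $0<\varepsilon<\varepsilon_0$, and take $n$ and $\Cc$ as in Lemma~\ref{lem:short}. We may assume that the curves of $\Cc$ are geodesics in $\Sigma_n$. They have disjoint collars of modulus at least $1/\varepsilon$. By Proposition~\ref{prp:small} and our hypothesis, the fundamental group of each piece has amenable image in $G$. The same is true of the union of a piece with its adjacent collars.

Every curve of $\Cc$ separates two distinct pieces. On each collar choose $\theta$ as in~\eqref{eq:theta}. For each piece $W$, let $\chi_W$ be $1$ on the part of $W$ outside the collars, and $0$ outside $W$ and its adjacent collars. On an adjacent collar, let it be whichever of $\cos\theta$ and $\sin\theta$ makes it continuous. Then $\sum_W\chi_W^2=1$. Proposition~\ref{prp:monotone} and Lemma~\ref{lem:localise}, with $\chi_0=0$, give
\[
e_0\le e_n\le\sum_W\int|\nabla\chi_W|^2\le3(k-3)\varepsilon.
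\]
Since $\varepsilon$ was arbitrary, $e_0=0$.
\end{proof}

It remains to assemble the induction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We induct on the largest number $k$ of marked points on a sphere, proving the statement for all $q$ at once. If $k\le2$, then all the fundamental groups are cyclic. So suppose that $k\ge3$ and that the theorem holds for smaller values. By Lemma~\ref{lem:return}, we may assume that $S$ is connected and $|P|=k$.

If $f$ has degree $1$, then it restricts to a homeomorphism of $\Sigma$. In this case $N_q(f)$ consists of all $q$-trivial loops, and $G_q(f)$ is virtually abelian by Lemma~\ref{lem:qtrivial}. Otherwise $f$ is a Thurston map. Then $e_0=0$, by Proposition~\ref{prp:bounded} if $(\Sigma_n)$ has bounded geometry and by Proposition~\ref{prp:degenerate} if it does not. So $G_q(f)$ is amenable by Lemma~\ref{lem:exists}.

The iterated monodromy group of a Thurston map is a quotient of $G_q(f)$, so the final statement follows.
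\end{proof}

\begin{rmk}
If $f$ is rational, we may take $h_0$ to be a M\"obius map, and then the pullback sequence is constant. The proof for rational maps therefore needs neither Section~\ref{sec:small} nor the induction, and Proposition~\ref{prp:cross} gives exact orthogonality without passing to a limit.
\end{rmk}

\begin{exm}\label{ex}
Let $\omega=e^{2\pi i/3}$ and $f(z)=1+(\omega-1)/z^3$. The critical points are $0$ and $\infty$, each of local degree $3$, and
\[
0\mapsto\infty\mapsto1\mapsto\omega\mapsto\omega.
\]
So $f$ is post-critically finite with no periodic critical point, and its Julia set is the whole sphere. Its orbifold has signature $(3,9,9)$ and is hyperbolic, so $f$ is not a Latt\`es map. The iterated monodromy group of $f$ is a contracting quotient of the $(3,9,9)$ triangle group whose limit space has conformal dimension $2$. By Theorem~\ref{thm:main}, it is amenable.
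\end{exm}

\end{document}
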